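\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title{\Large{DEMAILLY'S APPROXIMATION CONJECTURE FOR CURVES ON\\
A VECTOR SPACE MODULO A REDUCTIVE GROUP}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a projective GIT quotient of a vector space by a reductive group, with non-empty stable locus. We prove that J.-P.~Demailly's approximation conjecture holds on $X$ in bidimension $(1,1)$: every closed positive current of this bidimension is a weak limit of positive combinations of algebraic curves in $X$. In particular it holds on every smooth projective moduli space of stable quiver representations. No automorphisms of $X$ are needed. We approximate a smooth current by almost holomorphic surfaces, then make these holomorphic on branched covers by moving them inside the non-negative part of a Harder-Narasimhan filtration. The general case follows by regularization.
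\end{abstract}

\begin{section}{Introduction}\label{section:intro}

Let $G$ be a complex reductive group, $V$ a representation with $\CC[V]^G=\CC$, and $\chi$ a character of $G$. Assume that $V$ has a $\chi$-stable point, and let
$$X:=V^{ss}/\!\!/G={\rm Proj}\bigoplus_{j\geq0}\CC[V]^{G,\chi^j}.$$
After replacing $\chi$ by a power, this ring is generated by semi-invariants $p_0,\dots,p_N$ of weight $\chi$, which embed $X$ in $\PP^N$. Let $d$ bound their degrees. When $G$ is a torus we obtain the projective toric varieties. Other groups give flag manifolds of type $A$, moduli of representations of acyclic quivers, and the GIT moduli spaces of hypersurfaces. For example, if $m\geq5$ is odd, the quotient $(\PP^1)^m/\!\!/PGL_2$ for the symmetric polarization is of this form. It is a Fano manifold with finite automorphism group.

Demailly's conjecture \cite{D1}, also called the Hodge conjecture for positive currents, concerns a closed strongly positive current of bidimension $(p,p)$ on a projective $n$-fold. It predicts that, if the class of the current is a real combination of Hodge classes, then the current is a weak limit of effective real algebraic $p$-cycles. We prove this for $X$ and $p=1$. Since $X$ may be singular, we regard currents on $X$ as currents on $\PP^N$. Write $\omega$ for the Fubini-Study form, $\|T\|:=\langle T,\omega\rangle$, and $\K$ for the weak closure of the set of finite sums $\sum\lambda_i[C_i]$, where $\lambda_i\geq0$ and the $C_i\subset X$ are algebraic curves.

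\begin{thm}\label{thm:main}
Every closed positive current of bidimension $(1,1)$ supported in $X$ belongs to $\K$.
\end{thm}

For smooth $X$ this gives a Nakai-type criterion for forms which need not be closed. Suppose a smooth real $2$-form $\phi$ satisfies $\int_C\phi\geq c\deg C$ for some $c>0$ and all curves $C$. By Theorem~\ref{thm:main}, $\phi$ is positive on every non-zero closed positive current of bidimension $(1,1)$. By Hahn-Banach, some $\phi+d\sigma$ is therefore positive on every complex tangent line.

Demailly proved his conjecture for $p=n-1$. V.~Guedj \cite{Gu} refined this case, and D.~Coman and G.~Marinescu \cite{CM} treated certain wedge powers of $(1,1)$-currents. On the other hand, F.~Babaee and J.~Huh \cite{BH} disproved the conjecture for $p=2$ on a toric fourfold, and K.~Adiprasito and Babaee \cite{AdB} gave toric counterexamples whenever $2\leq p\leq n-2$. These results leave out $p=1$, $n\geq3$, where we know of no published proof even for $\PP^3$. The closest result is that of S.~Cattalani \cite{Ca}, whose approximating surfaces are only coarsely holomorphic. Theorem~\ref{thm:main} decides the remaining bidimension for the quotients above. We make no claim about arbitrary projective manifolds.

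In Section~\ref{section:surfaces} we approximate currents by almost holomorphic surfaces. The genus of these surfaces may be very large compared to their area, so the usual obstruction spaces are of no use. Section~\ref{section:multi} shows that, on a suitable branched cover, a $\db$-equation can be solved with a number of poles that does not depend on the genus. In Section~\ref{section:smooth} we combine these facts with the Harder-Narasimhan reduction of a principal $G$-bundle to treat smooth forms on manifolds mapping to $X$. In Section~\ref{section:general} we reduce arbitrary currents to these. For the standard theorems on positive currents (Siu, Skoda-El~Mir, the support theorems) we refer to \cite{D2}.

\end{section}

\begin{section}{Almost Holomorphic Surfaces}\label{section:surfaces}

On a Riemann surface, the $L^2$ norm $\|\cdot\|_2$ of a $1$-form and the $L^1$ norm $\|\cdot\|_1$ of a $2$-form do not depend on a choice of conformal metric. The first lemma is a form of Federer's approximation theorem; compare Section~4 of \cite{Ca}.

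\begin{lem}\label{lem:surfaces}
Let $T\neq0$ be a closed positive current of bidimension $(1,1)$ with compact connected support in a K\"ahler manifold $(Z,\varpi)$. There are compact connected Riemann surfaces $\Sigma_j$, smooth maps $f_j:\Sigma_j\to Z$ with images in a fixed compact set, and numbers $q_j>0$, such that
$$q_j^{-1}f_{j*}[\Sigma_j]\to T\qquad{\rm and}\qquad\|\db f_j\|_2^2=o(q_j).$$
\end{lem}

\begin{proof}
Embed a relatively compact neighborhood of the support isometrically in Euclidean space. Let $K$ be a connected compact polyhedral neighborhood of the support on which the nearest point retraction to $Z$ increases lengths by a factor at most $1+\epsilon$. By \cite[4.2.24]{F} there are real polyhedral chains $P_j\to T$ in $K$ whose masses satisfy ${\bf M}(P_j)+{\bf M}(\partial P_j)\to{\bf M}(T)$. Mass is lower semicontinuous, so ${\bf M}(\partial P_j)\to0$.

A real polygonal $1$-cycle which bounds in $K$ bounds a polyhedral chain of mass at most $C_K$ times its own. Indeed, write it as a positive combination of closed polygons, cone off the short ones, push the long ones into the $1$-skeleton of a fixed triangulation, and fill the resulting simplicial boundary by linear algebra. So we may assume $\partial P_j=0$.

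The cycle condition is linear with integer coefficients, so we may also assume that $q_jP_j$ is integral for some $q_j$. Gluing its triangles along cancelling edges gives a closed oriented surface. Join the components by tubes of negligible area, retract to $Z$, and mollify. Letting $\epsilon\to0$, we obtain smooth maps with $q_j^{-1}f_{j*}[\Sigma_j]\to T$ and $q_j^{-1}{\rm Area}(f_j)\to{\bf M}(T)$.

Give $\Sigma_j$ the conformal structure of the pulled-back metric plus a very small Riemannian metric. Then the energy $\|\partial f_j\|_2^2+\|\db f_j\|_2^2$ is $q_j({\bf M}(T)+o(1))$. Since $T$ is positive, ${\bf M}(T)=\langle T,\varpi\rangle$, so the same holds for $\int f_j^*\varpi=\|\partial f_j\|_2^2-\|\db f_j\|_2^2$. Subtract.
\end{proof}

It follows that the energy measures $q_j^{-1}f_{j*}(|df_j|^2dA)$ converge to a constant multiple of $T\wedge\varpi$.

\bigskip
\centerline{\bf Lifting to a vector bundle}
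\bigskip

Let $Y$ be a projective manifold of dimension $k\geq2$. By a \emph{balanced form} we mean a smooth, closed, strictly positive $(k-1,k-1)$-form $\Omega$. It is the $(k-1)$st power of a Hermitian metric, which is Gauduchon. Fix a volume form $dV$. The \emph{mean curvature} of a Hermitian holomorphic bundle with curvature $\Theta$ is the Hermitian endomorphism $K$ given by $i\Theta\wedge\Omega=K\,dV$. The next construction is modelled on the Thom form of V.~Mathai and D.~Quillen \cite{MQ}.

\begin{lem}\label{lem:lift}
If $\G\to Y$ has positive mean curvature, then $\Omega$ is the direct image of a smooth closed positive form $\tilde\Omega$ of bidimension $(1,1)$, with compact connected support in the total space of $\G$.
\end{lem}

\begin{proof}
Take a local unitary frame, with fiber coordinates $g_j$ and Chern connection matrix $A$. The forms $\zeta_j:=dg_j+\sum_lA_{jl}g_l$ have type $(1,0)$. Put $v:=\prod_ji\zeta_j\wedge\bar\zeta_j$, and define forms $v_{jl}$ in the $\zeta$'s and $\bar\zeta$'s by $i\zeta_a\wedge\bar\zeta_b\wedge v_{jl}=\delta_{aj}\delta_{bl}v$. Let $\psi\geq0$ be a smooth non-increasing function of $|g|^2$ with compact support, such that $-\psi'v$ has integral $1$ on each fiber. Set
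$$\tilde\Omega:=-\psi'\,\Omega\wedge v+\psi\,dV\wedge\sum_{j,l}K_{jl}v_{jl}.$$
This is independent of the frame, positive, and has direct image $\Omega$.

Over a point where $A=0$ we have $d\zeta_j=(\Theta g)_j$. Also $d|g|^2=\sum(\bar g_l\zeta_l+g_l\bar\zeta_l)$ and $\bar\zeta_b\wedge v_{jl}=\delta_{bl}\bar\zeta_j\wedge v_{jj}$. Hence $d|g|^2\wedge v=0$, and
$$\Omega\wedge dv=dV\wedge\sum_j(Kg)_j\,\bar\zeta_j\wedge v_{jj}+{\rm conjugate}
=d|g|^2\wedge dV\wedge\sum_{j,l}K_{jl}v_{jl}.$$
These two forms occur in $d\tilde\Omega$ with coefficients $-\psi'$ and $\psi'$. Each remaining term contains $dV$ and a further differential from $Y$. Thus $d\tilde\Omega=0$.
\end{proof}

\end{section}

\begin{section}{Multisections of Almost Flat Bundles}\label{section:multi}

In this section $\Sigma$ is a compact connected Riemann surface, and constants $C$ depend only on the ranks of the bundles involved. In particular they are independent of $\Sigma$. We use the Hilbert-Schmidt norm on endomorphisms.

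\begin{lem}\label{lem:metric}
Let $D=D'+D''$ be a unitary connection on a Hermitian bundle $(F,h_0)$ over $\Sigma$, and let $\alpha$ be a smooth ${\rm End}(F)$-valued $(0,1)$-form. There is a smooth metric $h$ with $h_0/2\leq h\leq2h_0$ whose curvature for the holomorphic structure $D''+\alpha$ satisfies
$$\|\Theta_h\|_1\leq C(\|\Theta_D\|_1+\|\alpha\|_2^2).$$
\end{lem}

\begin{proof}
Assume $\alpha\neq0$ and write $h=h_0(H\cdot,\cdot)$. The Chern connection is $D+\alpha+B$, where $HB=D'H-\alpha^*H$. If $|H-1|\leq1/2$, then
$$H\Theta_h=H\Theta_D+D'(H\alpha)+D''(D'H-\alpha^*H)+O(|\alpha|^2+|DH|^2).$$
Consider the $1$-form with Hermitian values
$$J(H):=DH-2(\alpha^*H+H\alpha).$$
The two middle terms above add up to $\frac12[\Theta_D,H]+\frac12(D''J^{1,0}-D'J^{0,1})$. The expression in parentheses is a constant multiple of $D^*J\,dA$. So it is enough to find a smooth $H$ with
\begin{equation}\label{eq:H}
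|H-1|\leq1/2,\qquad\|DH\|_2^2+\|D^*J(H)\|_1\leq C\|\alpha\|_2^2.
\end{equation}

Put $\lambda:=2\|J(1)\|_2^2$, so that $0<\lambda\leq C\|\alpha\|_2^2$. The convex functional
$$\|J(H)\|_2^2+\lambda\|H-1\|_\infty$$
attains its minimum on the Hermitian $H\in W^{1,2}\cap L^\infty$, by weak compactness. Comparing the minimizer with $1$ gives $|H-1|\leq1/2$ and $\|J(H)\|_2+\|DH\|_2\leq C\|\alpha\|_2$. Varying it in a smooth direction $\pm\xi$ gives $2|\langle J(H),J(\xi)\rangle|\leq\lambda\|\xi\|_\infty$, whence
$$|\langle J(H),D\xi\rangle|\leq C\|\alpha\|_2^2\,\|\xi\|_\infty.$$
Thus $D^*J(H)$ is a measure of mass at most $C\|\alpha\|_2^2$.

Finally let $H_t:=e^{-tD^*D}H$. The heat operator fixes $1$ and, by Kato's inequality, increases neither the sup norm nor the mass of a measure. Also $H_t\to H$ in $W^{1,2}$. The operator $\ell(H):=2D^*(\alpha^*H+H\alpha)$ is continuous from $W^{1,2}$ to $L^2$, and
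$$D^*J(H_t)=e^{-tD^*D}D^*J(H)+\big(e^{-tD^*D}\ell(H)-\ell(H_t)\big).$$
The last term tends to $0$ in $L^2$, so $H_t$ satisfies (\ref{eq:H}) for small $t$.
\end{proof}

Now let $E'$ be a Hermitian bundle of rank $M$ with a unitary connection $D$. Let $a$ and $b$ be smooth $(0,1)$-forms with values in ${\rm End}(E')$ and $E'$. Give $F:=\CC\oplus E'$ the holomorphic structure
$$(t,w)\mapsto(\db t,\;D''w+aw+bt).$$
On a branched cover of $\Sigma$, we call $w$ a \emph{meromorphic solution} of $D''w+aw+b=0$ if $(1,w)$ is a meromorphic section of the pullback of $F$.

\begin{lem}\label{lem:multi}
Let $0<r<1$, let $\nu\geq0$ be a non-zero continuous $2$-form on $\Sigma$, and let
$$\kappa>\|\Theta_D\|_1+\|a\|_2^2+r^{-2}\|b\|_2^2.$$
There are a connected branched cover $\pi:\Sigma'\to\Sigma$, of some degree $e$, and a meromorphic solution $w$ on $\Sigma'$, with at most $C\kappa e$ poles counted with multiplicity, such that
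$$\int_{\Sigma'}\min(1,|w|)\,\pi^*\nu\leq Cre\int_\Sigma\nu.$$
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:metric} to $F$ with $h_0=r^2|t|^2+|w|^2$, obtaining $h$ with $\|\Theta_h\|_1\leq C\kappa$. Let $\xi$ be the first Chern form of $\OO(1)$ on the bundle of lines $\PP F$. It is the sum of the fiberwise Fubini-Study form and a horizontal term bounded by $C|\Theta_h|$. So there is an area form $\beta$ on $\Sigma$, with rational integral at most $C\kappa$, for which $\Xi:=\xi+\beta$ is K\"ahler.

A K\"ahler form with rational class is a weak limit of currents $[Z]/l$, where $Z$ is a smooth divisor in $l$ times its class. Almost every sequence of divisors will do \cite{SZ}. Apply this to $\Xi$, then to $\Xi|_Z$, and so on. We find that $\Xi^M$ is a weak limit of currents $[\Sigma']/e$, where $\Sigma'$ is a smooth connected curve of class $e\,\Xi^M$, not contained in $\{t=0\}$.

Such a curve has degree $e$ over $\Sigma$ and is the graph of a meromorphic solution. The number of poles is its intersection number with $\{t=0\}$, which is
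$$e\int\xi\wedge\Xi^M=e\Big(-\deg F+M\int\beta\Big)\leq C\kappa e.$$
The function $\min(1,|w|/|t|)$ is continuous on $\PP F$. Since $h$ is comparable to $h_0$, its average for $\Xi^M$ on each fiber is at most $Cr$. The last inequality of the lemma now follows from weak convergence.
\end{proof}

\end{section}

\begin{section}{Approximation of Smooth Forms}\label{section:smooth}

Let $P\subset G$ be a closed subgroup and $W\subset V$ a $P$-invariant subspace. A \emph{$(P,W)$-family} over a projective manifold $Y$ consists of a principal $P$-bundle $Q\to Y$ and a section $s$ of $\E:=Q\times_PW$ whose values lie in $V^{ss}$. It determines a morphism
$$\mu=[p_0(s):\dots:p_N(s)]:Y\to X,$$
and $\mu^*\OO(1)$ is the line bundle associated to $Q$ by $\chi$.

A balanced form $\Omega$ defines slopes of torsion free sheaves on $Y$. Let ${\rm sl}_{\min}$ denote the smallest Harder-Narasimhan slope. We use the following theorem of C.~Li, C.~Zhang and X.~Zhang \cite{LZZ}: a holomorphic bundle on a compact Gauduchon manifold with ${\rm sl}_{\min}>0$ has a Hermitian metric of positive mean curvature.

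\begin{lem}\label{lem:correct}
Consider a $(P,W)$-family over $Y$, a balanced form $\Omega$, and an ample line bundle $L$ with ${\rm sl}_{\min}(\E\otimes L)>0$. There is a current $S\in\K$ with
$$S\geq\mu_*\Omega\qquad{\rm and}\qquad\|S\|\leq\|\mu_*\Omega\|+c\int_Yc_1(L)\wedge\Omega,$$
where $c$ depends only on $\dim V$, $d$ and $k=\dim Y$.
\end{lem}

\begin{proof}
Here $C$ may depend on all the data, while $c$ is as in the statement. Let $m$ be the rank of $\E$, and put
$$\G:={\rm Hom}((L^{-1})^{\oplus m},\E)=(\E\otimes L)^{\oplus m}.$$
By \cite{LZZ} and Lemma~\ref{lem:lift}, $\Omega$ lifts to a form $\tilde\Omega$ on the quasi-projective manifold $\G$. Apply Lemma~\ref{lem:surfaces} to $\tilde\Omega$. We drop the index $j$ and write the resulting maps as $\tilde f=(f,g)$, where $f:\Sigma\to Y$ and $g$ is a bounded section of $f^*\G$.

Choose a connection of type $(1,0)$ on $Q$, a metric on $\E$, and a metric of positive curvature on $L$. Every connection over a Riemann surface defines a holomorphic structure. Thus $f^*Q$ is a holomorphic $P$-bundle, and each $p_i$ defines a holomorphic map from $E:=f^*\E$ to the line bundle $\Lambda$ associated to $f^*Q$ by $\chi$. We have
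\begin{equation}\label{eq:deg}
\deg\Lambda=\int_\Sigma f^*\mu^*\omega=q(\|\mu_*\Omega\|+o(1)).
\end{equation}
Both $s$ and the tautological section over $\G$ are holomorphic, so
$$|\db(s\circ f)|+|\db g|\leq C|\db\tilde f|.$$

\emph{A linear equation.} By general position there is a smooth surjection $\iota:(L^{-1})^{\oplus(m+k)}\to\E$. Let $E':=(f^*L^{-1})^{\oplus(2m+k)}$, with the pulled-back unitary connection $D$. For $0<\eta<1$ put
$$\Phi:=(g,\eta\iota):E'\to E.$$
If $\sigma$ is the least singular value of $g$, then the right inverse $\Phi^+:=\Phi^*(\Phi\Phi^*)^{-1}$ has norm at most $C/(\sigma+\eta)$. Set $a:=\Phi^+\db\Phi$ and $b:=\Phi^+\db(s\circ f)$. Then
\begin{equation}\label{eq:linear}
\db(s\circ f+\Phi w)=\Phi(D''w+aw+b),
\end{equation}
and
$$\|a\|_2^2+r^{-2}\|b\|_2^2\leq\frac{C}{\eta^2r^2}\|\db\tilde f\|_2^2+C\int_\Sigma\frac{\eta^2}{(\sigma+\eta)^2}|d\tilde f|^2dA.$$
For fixed $\eta$, the last term divided by $q$ converges to a multiple of the integral of $\eta^2/(\sigma+\eta)^2$ against the trace measure of $\tilde\Omega$. This tends to $0$ with $\eta$, because $\tilde\Omega$ is smooth and $\sigma>0$ almost everywhere on $\G$. So if $\eta$ and $r$ tend to $0$ slowly enough along our sequence, the left side is $o(q)$. As $L$ has positive curvature, we also have
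$$\int|f^*c_1(L)|\leq\int f^*c_1(L)+C\|\db f\|_2^2.$$
We may therefore apply Lemma~\ref{lem:multi} with $\nu=|d\tilde f|^2dA$ and
$$\kappa=q\Big(c\int_Yc_1(L)\wedge\Omega+o(1)\Big).$$

\emph{The algebraic curves.} Let $\pi:\Sigma'\to\Sigma$ and $w$ be given by that lemma. By (\ref{eq:linear}), $u:=s\circ f\circ\pi+\Phi w$ is a meromorphic section of $\pi^*E$, with poles bounded by those of $w$. Semistability is open and $s(Y)$ is compact, so $u$ is semistable wherever $|w|$ is small. Hence the $p_i(u)$ do not all vanish identically, and they define a holomorphic map $\gamma:\Sigma'\to X$. They are meromorphic sections of $\pi^*\Lambda$ with poles bounded by $d$ times those of $w$. By (\ref{eq:deg}),
\begin{equation}\label{eq:mass}
\frac1{eq}\int_{\Sigma'}\gamma^*\omega\leq\|\mu_*\Omega\|+c\int_Yc_1(L)\wedge\Omega+o(1).
\end{equation}
Put $\gamma_0:=\mu\circ f\circ\pi$. We have ${\rm dist}(\gamma_0,\gamma)\leq C\min(1,|w|)$, so
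\begin{equation}\label{eq:near}
\frac1{eq}\int_{\Sigma'}{\rm dist}(\gamma_0,\gamma)\,|d\gamma_0|^2dA\leq Cr\to0.
\end{equation}

\emph{The limit.} The closed currents $(eq)^{-1}(\gamma_0,\gamma)_*[\Sigma']$ on $\PP^N\times\PP^N$ have bounded mass. Let $\Gamma$ be the limit of a subsequence. It is positive of bidimension $(1,1)$, because the normalized $\db$-energies tend to $0$. Its first projection is $\mu_*\Omega$. Its second projection $S$ lies in $\K$ and has the required mass by (\ref{eq:mass}).

By (\ref{eq:near}), the part of $\Gamma$ off the diagonal $\Delta$ has zero first projection. The part on $\Delta$ is closed by the Skoda-El~Mir theorem, so it is the direct image of a current on $\Delta$. Its two projections thus coincide, and both equal $\mu_*\Omega$. Hence $S\geq\mu_*\Omega$.
\end{proof}

\bigskip
\centerline{\bf The Harder-Narasimhan reduction}
\bigskip

The bundle $Q\times_GV$ of a $(G,V)$-family may have negative slopes. Because $G$ is reductive, we can remove them by reducing the structure group.

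\begin{lem}\label{lem:smooth}
For every $(G,V)$-family over $Y$ and every balanced form $\Omega$ on $Y$, we have $\mu_*\Omega\in\K$.
\end{lem}

\begin{proof}
Passing to an \'etale cover of $Y$, we may assume that $Q$ is a principal bundle for the identity component $G^\circ$. For each representation $U$ of $G^\circ$, the associated bundle $U_Q$ has a Harder-Narasimhan filtration $U_Q^{\geq t}$, indexed by real slopes. These filtrations are functorial in $U$. They are exact in $U$, since exact sequences of representations split. The numerical class of $\Omega$ is movable, so tensor products of semistable sheaves are semistable modulo torsion \cite{GKP}. Thus the filtrations are generically compatible with tensor products.

There are countably many $U$ up to isomorphism. At a very general point $y\in Y$ we therefore obtain an exact tensor filtration of the fiber functor of $G^\circ$. Every such filtration is the filtration by weights of a real cocharacter $\lambda$ \cite{Co}. So the fiber of $V_Q^{\geq0}$ at $y$ has the form $W=V^{\lambda\geq0}$.

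Subspaces of this form fall into finitely many $G^\circ$-orbits, and their stabilizers are parabolic. Hence, for one such $W$ with stabilizer $P$, the subsheaf $V_Q^{\geq0}$ is given by a rational section of the projective morphism $Q/P\to Y$. Resolve this section by a modification $Y'\to Y$. The section $s$ lies in $V_Q^{\geq0}$, since $\OO_Y$ has no non-zero map to a torsion free sheaf whose Harder-Narasimhan slopes are all negative. We have obtained a $(P,W)$-family over $Y'$ inducing the same map to $X$.

Fix an ample $L'$ on $Y'$ and an integer $l>0$. Take a smooth finite cover $Y''\to Y'$ on which $L'$ becomes $L^{\otimes l}$ \cite[4.1.10]{L}. Let $\Omega''$ be the pullback of $\Omega$, divided by the degree of the cover. Then
$$\mu_*\Omega''=\mu_*\Omega,\qquad0<\int c_1(L)\wedge\Omega''=\frac1l\int_{Y'}c_1(L')\wedge\Omega.$$
The Harder-Narasimhan filtration of $V_Q$ pulls back, after saturation, to the one defined by $\Omega''$. Indeed, on a Galois closure the latter is invariant, so it descends generically, and divisors contracted in $Y$ have degree zero. Thus the bundle $\E$ of our $(P,W)$-family has ${\rm sl}_{\min}(\E)\geq0$ for $\Omega''$, and ${\rm sl}_{\min}(\E\otimes L)>0$.

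The smallest slope is superadditive in the polarizing class. So the last inequality persists for the balanced form $\Omega''+\epsilon\,\omega_{Y''}^{k-1}$, where $\omega_{Y''}$ is K\"ahler and $\epsilon$ is small. Apply Lemma~\ref{lem:correct}, let $\epsilon\to0$, and then let $l\to\infty$. The constant $c$ does not change, so the excess mass tends to zero.
\end{proof}

\end{section}

\begin{section}{Approximation of Arbitrary Currents}\label{section:general}

Lemma~\ref{lem:smooth} does not require $\mu$ to be dominant, nor the class of $\Omega$ to be algebraic. This lets us work on each subvariety of $X$ separately. We need one more lemma. The first step of its proof follows an idea of T.-C.~Dinh, D.-B.~Nguyen and V.-A.~Nguyen \cite{DNN}. The second uses kernels near the diagonal in the manner of Dinh and N.~Sibony \cite{DS1}.

We recall three facts about a positive $dd^c$-closed current $R$ of bidegree $(1,1)$ on a compact $k$-fold. First, by Skoda's monotonicity formula, the ratios $\epsilon^{2-2k}\,{\rm mass}(R|_{B(y,\epsilon)})$ are uniformly bounded and converge to a Lelong number $\nu(R,y)$. Second, the restriction of $R$ to a smooth connected compact divisor is a constant multiple of the integration current \cite{Ba}. Third, on any smooth modification there is a positive $dd^c$-closed current with direct image $R$ whose Aeppli class is the pullback of that of $R$ \cite{AlB}.

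\begin{lem}\label{lem:reg}
Let $T$ be a closed positive current of bidimension $(1,1)$ on a projective manifold $Y$ of dimension $k\geq2$. If $T$ has no mass on proper subvarieties, then it is a weak limit of balanced forms.
\end{lem}

\begin{proof}
We may assume $k\geq3$, by taking the product of $T$ with a smooth probability measure on $\PP^1$. Fix an integral K\"ahler form $\omega_Y$. Let $\phi$ be a smooth real $(1,1)$-form which is non-negative on all balanced forms. By Hahn-Banach it suffices to show that $\langle T,\phi\rangle\geq0$.

The space of smooth closed real $(k-1,k-1)$-forms contains an interior point of the positive cone. By the M.~Riesz extension theorem, there is a positive $(1,1)$-current $R$ with
\begin{equation}\label{eq:R}
\langle R,\beta\rangle=\int\phi\wedge\beta\qquad\mbox{for every smooth closed $(k-1,k-1)$-form $\beta$.}
\end{equation}
For a large constant $A$, the current $R':=R-\phi+A\omega_Y$ is positive and $dd^c$-closed, with the Aeppli class of $A\omega_Y$. It has the same Lelong numbers as $R$.

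\emph{Step 1: for $\delta>0$, the set $Z_\delta:=\{\nu(R,\cdot)\geq\delta\}$ lies in a proper subvariety.} Blow up finitely many points of $Z_\delta$, with exceptional divisors $E_i$, and let $\hat R$ be the lift of $R'$. Its restriction to $E_i$ is some $m_i[E_i]$.

In coordinates at the $i$th point, let $u_\epsilon$ be a smooth radial plurisubharmonic function which equals $\log|z|^2$ for $|z|\geq2\epsilon$ and has Levi form at least ${\rm const}\cdot\epsilon^{-2}$ for $|z|\leq\epsilon$. The form
$$(dd^cu_\epsilon)^{k-1}-(dd^c\log|z|^2)^{k-1}$$
extends to a smooth closed form on the blowup, supported over $\{|z|\leq2\epsilon\}$. Its pairing with $\hat R$ equals its pairing with $A\omega_Y$, which tends to $0$. On this support, the second term contributes $m_i$ in the limit, and the first at least a constant times $\delta$. Hence $m_i\geq\delta'$, with $\delta'>0$ depending only on $\delta$ and $k$.

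The class $A[\omega_Y]-\delta'\sum[E_i]$ thus contains a positive $dd^c$-closed current, and so do its pullbacks to modifications. It is therefore non-negative on strongly movable curves, hence pseudo-effective \cite{BDPP}. So $A[\omega_Y]$ contains a closed positive current with Lelong number at least $\delta'$ at each chosen point. Let the points exhaust a countable dense subset of $Z_\delta$, take a weak limit, and apply Siu's theorem.

It follows that $\nu(R,y)=0$ for almost every $y$ with respect to the trace measure of $T$.

\emph{Step 2: a kernel.} Take sections of an ample line bundle on $Y\times Y$ which generate the ideal of the diagonal $\Delta$. Let $\rho^2$ be the sum of their squared norms, for a metric with K\"ahler curvature $\varpi$. Then $\rho$ is comparable to the distance from $\Delta$. The forms
$$\theta_\epsilon:=\varpi+dd^c\log(\rho^2+\epsilon^2)$$
are semipositive, and $\theta_0$ extends smoothly from the complement of $\Delta$ to the blowup of $\Delta$. Let $\Psi$ be the form $\theta_0^k$ off $\Delta$. It involves at most $2k-2$ differentials along the exceptional fibers, so $|\nabla^j\Psi|\leq C_j\rho^{2-2k-j}$.

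With $\tau:=\rho^2/(\rho^2+\epsilon^2)$ we have
$$\theta_\epsilon=\tau\theta_0+(1-\tau)\varpi+d\tau\wedge d^c\log\rho^2.$$
Computing on the blowup gives $\theta_\epsilon^k\to[\Delta]+\Psi$, so $\Psi$ is a closed current. The blowup and its exceptional divisor are both smooth over the second factor. So the convergence is uniform in the second variable after integration against a smooth form in the first.

By Hodge theory, $\Psi=\Psi_h+dd^cU$, where $\Psi_h$ is harmonic and $U$ is obtained from $\Psi$ by a pseudodifferential operator of order $-2$. We claim that
$$|\nabla^jU|\leq C\rho^{4-2k-j}\qquad(j\leq2).$$
Near a point at distance $\rho$ from $\Delta$, the contribution of a ball of radius comparable to $\rho$ and away from $\Delta$ obeys this bound by rescaled Schauder estimates. On a dyadic shell of larger radius $t$, the $j$th derivative of the kernel is $O(t^{2-4k-j})$ and $\Psi$ has mass $O(t^{2k+2})$. These contributions sum to the stated bound because $k\geq3$.

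Cutting off $U$ inside $\{\rho\leq\epsilon\}$, we obtain smooth closed forms $\Psi_\epsilon$ which equal $\Psi$ on $\{\rho\geq\epsilon\}$ and are $O(\epsilon^{2-2k})$ on $\{\rho\leq\epsilon\}$.

\emph{Step 3.} Since $T$ is closed, (\ref{eq:R}) shows that $R\otimes T$ and $\phi\otimes T$ agree on smooth closed $(k,k)$-forms. By Step~2,
$$\langle T,\phi\rangle=\lim_{\epsilon\to0}\langle\phi\otimes T,\theta_\epsilon^k-\Psi_\epsilon\rangle
=\lim_{\epsilon\to0}\langle R\otimes T,\theta_\epsilon^k-\Psi_\epsilon\rangle.$$
For the same reason, $\langle R\otimes T,\theta_\epsilon^k\rangle$ has a finite limit. By Fatou's lemma, this limit is at least the integral of the positive form $\Psi$ against $R\otimes T$ off $\Delta$. That integral bounds the contribution of $\Psi_\epsilon$ on $\{\rho\geq\epsilon\}$. The remaining contribution is at most
$$C\int_Y\epsilon^{2-2k}\,{\rm mass}(R|_{B(y,C\epsilon)})\;(T\wedge\omega_Y)(y),$$
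which tends to $0$ by Step~1 and dominated convergence. Hence $\langle T,\phi\rangle\geq0$.
\end{proof}

\bigskip
\centerline{\bf Proof of Theorem~\ref{thm:main}}
\bigskip

Let $T$ be a closed positive current of bidimension $(1,1)$ supported in $X$. For each $j$, restrict $T$ to a countable union of subvarieties of dimension at most $j$ carrying the largest possible mass. These restrictions are closed, by the Skoda-El~Mir theorem and monotone convergence. Taking successive differences, we write $T$ as a countable sum, convergent in mass, of closed positive currents. Each summand is supported in an irreducible subvariety $Z\subset X$ and has no mass on its proper subvarieties.

Since $\K$ is a closed convex cone, we may assume that $T$ is one such summand. If $Z$ is a curve, then $T$ is a multiple of $[Z]$. So suppose $k:=\dim Z\geq2$.

There is a projective manifold $Y$ with a $(G,V)$-family for which $\mu:Y\to Z$ is surjective and generically finite. If $G$ acts freely on $V^{ss}$, any resolution of $Z$ will do. In general, since $V$ has a stable point, Kirwan's partial desingularization \cite{K,ER} gives a proper Deligne-Mumford stack which maps to $[V^{ss}/G]$ and surjects onto $X$. This stack has a finite cover by a scheme \cite[Proposition~2.6]{V}. Take a subvariety of that scheme which is generically finite over $Z$, and let $Y$ be a projective resolution of it.

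Over a smooth Zariski open subset of $Z$ the map $\mu$ is a finite covering. Pull $T$ back there and divide by the degree. The result has finite mass in $Y$. Indeed, choose a finite linear projection $Z\to\PP^k$. Our current is dominated by the strict transform to $Y$ of the image of $T$ in $\PP^k$, and strict transforms under surjective maps of compact K\"ahler manifolds have finite mass \cite{DS2}.

Let $T_Y$ be its extension by zero. It is closed by the Skoda-El~Mir theorem, it has no mass on proper subvarieties, and $\mu_*T_Y=T$. By Lemma~\ref{lem:reg} it is a limit of balanced forms $\Omega_j$. Each $\mu_*\Omega_j$ lies in $\K$ by Lemma~\ref{lem:smooth}, and therefore so does $T$. \qed

\end{section}

\end{document}
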